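\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}[corollary]{Lemma}
\newtheorem{proposition}[corollary]{Proposition}
\newtheorem{conjecture}[corollary]{Conjecture}
\newtheorem{remark}{Remark}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\Vol}{\operatorname{Vol}}

\title{The topology of three-dimensional Brownian motion\\ is random and rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the traces of two independent Brownian motions in $\R^3$ are a.s.\ not homeomorphic, even locally and even as abstract spaces. A single trace has no local homeomorphism other than the identity. As a consequence, independent traces have non-isomorphic fundamental groups, and these groups have only inner automorphisms. We also prove that on a closed three-manifold, the self-intersections of one infinite Brownian path, known only up to a change of time, determine the path and the Riemannian manifold up to homothety.
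\end{abstract}

\section{Introduction}
\subsection{Initial Overview}

Let $B$ be a Brownian motion in $\R^d$, and call $X=B[0,1]$ its trace. As a topological space, $X$ is the interval $[0,1]$ with $s$ and $t$ glued whenever $B_s=B_t$. How much gluing takes place depends on the dimension \cite[Chapter 9]{MP}:
\begin{itemize}
\item If $d\geq 4$, there are no double points, and $X$ is an arc.
\item If $d=3$, double points are dense in $X$, and there are no triple points.
\item If $d=2$, there are points of every finite multiplicity.
\end{itemize}
Three is therefore the only dimension in which $X$ is neither an arc nor given as a subset of the plane. Several individual features of the trace are known there. It is knotted \cite{Ken}, it has cut points \cite{Bur,Law}, and certain double points with a separation property do not occur \cite{GLLQ}. Its intrinsic distances have recently been studied by Shiraishi \cite{Shi} and by B\"aumler and Hutchcroft \cite{BH}. These results describe properties shared by almost all samples. They leave open whether almost all samples are the same topological space.

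Yearwood \cite{Yea} asked this question for $SLE_\kappa$. He showed that no homeomorphism of the closed half-plane matches the ranges of two independent curves when $\kappa\in(4,8)$, or the curves themselves when $\kappa\geq8$. His invariants are random sequences, read off from the order in which the curve visits the two sides of the boundary. They rely on the ambient half-plane, and nothing in the spatial trace plays that role. The obvious substitute is the list of \emph{beads}, the pieces between consecutive cut points (the term is from \cite{Vir}). This list is of no immediate use. A countable dense order with i.i.d.\ labels from a countable set has a deterministic isomorphism type, so one would first have to know that a single bead can have uncountably many shapes.

In this paper we settle the question in three dimensions, for homeomorphisms which are only defined on a small open piece of the trace. We then consider a path which is dense in a closed three-manifold, the counterpart of the space-filling phase of $SLE$. There the topology of the curve determines all of its geometry. To our knowledge both results are new.

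\subsection{Summary of results}

From now on $d=3$.

\begin{theorem}\label{thm1}
Let $X=B[0,1]$ be the trace of a Brownian motion in $\R^3$.
\begin{enumerate}
\item[(i)] Fix any separable metric space $Z$. A.s., no nonempty open subset of $X$ is homeomorphic to an open subset of $Z$. In particular, this holds when $Z$ is an independent copy of $X$.
\item[(ii)] A.s., every homeomorphism between two open subsets of $X$ is the identity map.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
The fundamental groups of two independent copies of $X$ are a.s.\ not isomorphic. A.s., every automorphism of $\pi_1(X)$ is inner.
\end{corollary}

The proof looks at the point where a bead ends. A trace has only countably many points that look like this, so a homeomorphism has only countably many places to send it. On the way to such a point, we count disjoint separating continua with at most $m$ boundary points, for two values of $m$. The relative growth of the two counts is a topological invariant up to a bounded error. We show that it can be changed at arbitrarily small scales, at bounded cost in probability.

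The plan of finding infinitely many random combinatorial choices in an invariant follows \cite{Yea}. Changing the connections of a random curve by local resampling is familiar from work on $SLE$ and its loop ensembles \cite{MSW,AMY}. The method of finding many good scales around all points at once is borrowed from \cite{MQ,GM}.

Our second result concerns curves modulo parametrization. A \emph{homothety} is a bijection which multiplies all distances by one constant.

\begin{theorem}\label{thm2}
For each closed connected smooth Riemannian three-manifold $M$ there is a set $\Omega_M$ of paths $[0,\infty)\to M$, of full measure for Brownian motion from any starting point, with the following property. Suppose that $\gamma\in\Omega_M$, that $\gamma'\in\Omega_{M'}$, and that $\theta$ is an increasing homeomorphism of $[0,\infty)$ such that
\[
\gamma(s)=\gamma(t)\iff\gamma'(\theta(s))=\gamma'(\theta(t))\qquad\text{for all }s,t\geq0.
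\]
Then there is a homothety $\Phi:M\to M'$ with $\Phi\circ\gamma=\gamma'\circ\theta$.
\end{theorem}

In particular, a homeomorphism $M\to M'$ which takes one Brownian curve to another must be a homothety, however the two curves are coupled.

\begin{remark}
A finite stretch of a path in $\R^3$ does not have this property. Choose a cut time $s\in(0,1)$ of the planar path $(B^1,B^2)|_{[0,1]}$, as a function of that path, and replace $B^3_u$ by $2B^3_s-B^3_u$ for $u\geq s$. Since $s$ is independent of $B^3$, the result is a Brownian motion. It has exactly the same pairs of intersection times in $[0,1]$ as $B$. It agrees with $B$ up to time $s$ and not afterwards, so it is not the composition of $B$ with a similarity.
\end{remark}

Our invariant lives inside the trace. We expect, but do not prove, that the randomness is also visible from outside.

\begin{conjecture}
For independent traces $X$ and $X'$, the open three-manifolds $\R^3\setminus X$ and $\R^3\setminus X'$ are a.s.\ not homeomorphic.
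\end{conjecture}

\section{Preliminaries}

We write $f[a,b]$, $f[a,b)$, and so on for images of intervals under a path $f$. A \textit{\textbf{chord}} of $f$ is a pair of times $u<v$ with $f(u)=f(v)$. A \textit{\textbf{cut time}} of $f:[a,b]\to\R^3$ is a time $s$ with $f[a,s)\cap f(s,b]=\emptyset$. Equivalently, there is no chord with $u<s<v$. The cut times form a closed set.

A continuum is a nonempty compact connected metric space. We write $(Z,z)\approx(Z',z')$ if some homeomorphism between open neighborhoods of $z$ and $z'$ takes $z$ to $z'$. Events asserting the existence of finitely many times, continua or local homeomorphisms are analytic. We use ``measurable'' to mean universally measurable, which covers these events.

Brownian motion in $\R^3$ starts from $0$ and is defined for all $t\geq0$. We use the following almost sure facts. The first two can be found in \cite[Chapters 4, 8 and 9]{MP}.
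\begin{enumerate}
\item[(B1)] A given point is not visited at a positive time, and no point is visited three times. The latter also holds for finitely many independent Brownian bridges with distinct endpoints, counted together.
\item[(B2)] The image of each nondegenerate compact interval is nonpolar and has zero two-dimensional Hausdorff measure $\cH^2$.
\item[(B3)] In dimensions two and three, $B|_{[0,1]}$ has a cut time in $(0,1)$ \cite{Bur,Law}.
\end{enumerate}
We also use two classical results from topology.
\begin{enumerate}
\item[(T1)] A compact set $F\subset\R^3$ with $\cH^2(F)=0$ has topological dimension at most one, and it disconnects no connected open subset of $\R^3$ \cite[Chapters IV and VII]{HW}.
\item[(T2)] Call a point of a locally connected continuum \emph{locally separating} if it disconnects one of its connected open neighborhoods. All but countably many locally separating points have arbitrarily small neighborhoods with two boundary points \cite[Chapter III, \S9]{Why}.
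\end{enumerate}

All of our constructions are assembled from the next two moves.

\begin{lemma}\label{moves}
\begin{enumerate}
\item[(a)] Let $[c,d]$ be interior to the time interval of a Brownian bridge or motion, and let $O$ be an open ball. With positive probability, the restriction to $[c,d]$ stays in $O$ and has a cut time in $(c,d)$ at which it is at neither of its endpoints.
\item[(b)] Let $U\subset\R^3$ be connected and open, let $F$ be compact with $\cH^2(F)=0$, and let $T\subset U\setminus F$ be compact and nonpolar. A Brownian bridge with endpoints in $U\setminus F$ has positive probability to stay in $U\setminus F$ and hit $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the law of the restriction is equivalent to Wiener measure with a Lebesgue distributed starting point, so (B1) and (B3) apply. In (b), the set $U\setminus F$ is connected by (T1), so its Dirichlet heat kernel is strictly positive. The killed motion hits the nonpolar set $T$ during the middle third of the time interval with positive probability. It then has positive density at the prescribed endpoint.
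\end{proof}

A piece as in (a), with a chosen cut time, is a \textit{\textbf{gate}}. The images of its two halves have exactly one point in common.

\begin{lemma}\label{count}
Let $R$ be the image of a finite union of compact intervals under a continuous map to $\R^3$ which takes no value three times. Given $m$ and $\delta>0$, there is a finite bound on the number of pairwise disjoint continua in $R$ which have diameter at least $\delta$ and at most $m$ boundary points in $R$.
\end{lemma}
\begin{proof}
Suppose that there are $q$ intervals, and let $W$ be such a continuum. Deleting the times mapped to $\partial W$ leaves at most $q+2m$ intervals. Each is mapped into $W$ or into its complement. Since $W$ is connected, one of those mapped into $W$ has an image of diameter at least $\delta/(q+2m)$. By uniform continuity, its length is bounded below. Disjoint continua give disjoint intervals.
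\end{proof}

We next set up the scales. Put
\[
A=\{1<|y|<3\},\qquad A^+=\{\tfrac12<|y|<6\},\qquad \Sigma=\{|y|=2\}.
\]
An \textit{\textbf{excursion}} of a path begins when it hits $\overline A$ and ends when it next leaves $A^+$. Let $\nu$ be the law of a Brownian motion started from normalized area measure on $\partial A$ and stopped on leaving $A^+$. By the formula for the Poisson kernel, there is $C\geq1$ such that, from any starting point outside $A^+$, the possibly defective law of the first excursion is at most $C\nu$.

Let $r_k=100^{-k}$ for $k\geq1$. The cubes of \emph{level} $k$ are the half-open cubes of the grid with mesh $r_k/10$. We only use cubes which meet $\{|y|\geq1\}$. To a level $k$ cube $Q$ with center $z_Q$ we attach the shells $z_Q+r_kA$ and $z_Q+r_kA^+$. Let $\Gamma(Q)$ be the list of excursions of $B$ for these shells, brought to unit size by Brownian scaling. It is finite by transience. Along a decreasing sequence of cubes, the outer shells are nested and have disjoint closures. Write $Q_k(y)$ for the level $k$ cube containing $y$.

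\begin{lemma}\label{good}
There are constants $j_0$ and $\varepsilon>0$ with the following property. For $1\leq j\leq j_0$, let $\cB_j$ be a measurable set of lists of $j$ excursions with $\nu^{\otimes j}(\cB_j)\leq\varepsilon$. Call $Q$ \emph{good} if $\Gamma(Q)$ has length at most $j_0$ and belongs to no $\cB_j$. Then a.s., for every $y$ with $|y|\geq1$ and all large $n$, at least half of $Q_1(y),\dots,Q_n(y)$ are good.
\end{lemma}
\begin{proof}
Fix cubes $Q_1\supset\dots\supset Q_n$ of levels $1,\dots,n$, and let $J$ be the total number of their excursions. The function $u(y)=|y-z_{Q_n}|^{-1/2}$ is strictly superharmonic. By scaling and compactness, each excursion multiplies the conditional mean of $u(B)$ by at most a universal constant $\rho<1$. Between excursions, $u(B)$ is a supermartingale. Since $u(0)\leq2$ and $u\geq1$ on all the shells,
\[
\Prob[J>l]\leq2\rho^{\,l}.
\]
Choose an integer $b$ with $\rho^b\leq10^{-7}$, and set $j_0=4b$.

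Now list the levels of the excursions in chronological order. The resulting word starts with $1$ and has steps in $\{-1,0,1\}$, so there are at most $3^{bn}$ possible words of length at most $bn$. At the end of an excursion, the path is outside all the open outer shells. By the strong Markov property, the joint law of the rescaled excursions, on the event that the word is a given one of length $J$, is at most $C^J\nu^{\otimes J}$.

If $J\leq bn$, at most $n/4$ of the cubes have more than $j_0$ excursions. If in addition fewer than half are good, then at least $n/4$ have their list in some $\cB_j$. The probability that fewer than half are good is therefore at most
\[
2\cdot10^{-7n}+(3C)^{bn}\,2^n\,\varepsilon^{n/4}.
\]
For small enough $\varepsilon$, this is at most $3\cdot10^{-7n}$. A bounded region meets $O(10^{6n})$ cubes of level $n$, so the Borel--Cantelli lemma completes the proof.
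\end{proof}

Finally, we describe how to resample the path near a cube $Q$. A \emph{schedule} is a finite family of closed intervals with positive rational endpoints, each assigned to an excursion number, such that intervals with the same number are disjoint. Choose a schedule independently of $B$, from a fixed law which gives each one positive probability. If every interval is interior to the lifetime of the corresponding rescaled excursion, replace the path on these intervals by independent Brownian bridges conditioned to stay in $A^+$. Otherwise do nothing. Call the result $\widetilde B^Q$.

This operation changes neither the lifetimes nor the endpoints of the excursions. By the Markov property, it samples the erased pieces from their conditional law given the rest. Hence, for $Q$ of level $k$,
\begin{equation}\label{resample}
\widetilde B^Q\text{ has the law of }B,\qquad\text{and}\qquad\sup_s|\widetilde B^Q_s-B_s|\leq12r_k.
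\end{equation}

\section{Proof of Theorem 1}

Let $t$ be the first cut time of $B|_{[0,1]}$ with $|B_t|\geq1$, if there is one, and set
\[
x=B_t,\qquad Y=B[0,t].
\]
Let $\cG$ be the set of paths for which $t$ exists, $|x|>1$, $x\neq B_1$, and no point is visited three times during $[0,1]$. On $\cG$, the point $x$ is the far end of a bead which crosses the unit sphere.

\begin{lemma}\label{positive}
$\Prob[\cG]>0$.
\end{lemma}
\begin{proof}
Divide $[0,1]$ into six equal intervals, and call the pieces of path $P_1,\dots,P_6$. Let $U=\{|y|>1\}$. With positive probability, $P_1$ stays in the open unit ball, $P_3$ stays in $U$, and $P_4$ hits $P_1$ and ends in $U$. By Lemma \ref{moves}, we may then ask that $P_6$ be a gate in $U$ disjoint from these four pieces. Finally, we may ask that $P_5$ stay in $U$, hit $P_3$, and avoid the second half of the gate.

The two hits give overlapping chords, which exclude cut times from some time in the first interval to some time in the fifth. So no cut time has its position on the unit sphere. The gate supplies a cut time less than $1$ with position in $U$. The remaining conditions hold a.s.\ by (B1) and time reversal.
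\end{proof}

Say that a set $W\subset Y$ \textit{\textbf{blocks}} a point $y$ if it meets every path in $Y$ from $0$ to $y$.

\begin{lemma}\label{bead}
For every path in $\cG$, the following hold.
\begin{enumerate}
\item[(a)] No single point $y\neq x$ with $|y|\geq1$ blocks $x$.
\item[(b)] For every neighborhood $U$ of $x$, some compact path-connected subset of $Y\setminus\{x\}$ contains $Y\setminus U$.
\item[(c)] The point $x$ is locally separating in $X$, and each sufficiently small open neighborhood of $x$ in $X$ has at least three boundary points.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose that $y$ blocks $x$. Let $s_1\leq s_2$ be its first and last visits before $t$; there are no others. Then $B[0,s_1)$ and $B(s_2,t]$ are disjoint, and $B(s_1,s_2)$ does not meet both. If it misses the former, then $s_1$ is a cut time of $B|_{[0,t]}$. Otherwise $s_2$ is. Since $t$ is a cut time of $B|_{[0,1]}$, so is this earlier time. This contradicts the definition of $t$.

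(b) If $x$ is not visited before $t$, take $B[0,t-\eta]$ for small $\eta$. Otherwise $x=B_s$ for exactly one $s<t$, and $s$ is not a cut time. So there is a chord $u<s<v$. We have $v\leq t$ since $t$ is a cut time, and $v\neq t$ since $x$ is not a triple point. Take $B[0,s-\eta]\cup B[s+\eta,t-\eta]$.

(c) The nondegenerate continua $Y$ and $B[t,1]$ cover $X$ and meet only at $x$, so $x$ separates $X$. The boundary of a small neighborhood of $x$ meets $B[t,1]$. Its intersection with $Y$ blocks $x$, and so has at least two points by (a).
\end{proof}

The main work is to prove the following statement.

\begin{proposition}\label{diffuse}
Fix a path in $\cG$, with associated pair $(Y^\circ,x^\circ)$. Then
\[
\Prob\big[\cG,\ (Y,x)\approx(Y^\circ,x^\circ)\big]=0.
\]
\end{proposition}

\paragraph{The invariant.}
An \textit{\textbf{$m$-band}} is a continuum $W\subset Y\cap\{|y|\geq1\}$ which does not contain $x$, blocks $x$, and has at most $m$ boundary points in $Y$. For every open neighborhood $V$ of $x$ and every $m$,
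\begin{equation}\label{finite}
\text{families of disjoint $m$-bands, none contained in $V$, have bounded size.}
\end{equation}
Indeed, by Lemma \ref{bead}(a), each point of the compact set $\{y\in Y\setminus V:|y|\geq1\}$ has a neighborhood which is avoided by some path from $0$ to $x$. So the bands meeting this set have diameter bounded below, and Lemma \ref{count} applies.

For $y\in Y\setminus\{x\}$, let $N_m(y)$ be the largest number of pairwise disjoint $m$-bands which block $y$. It is finite by \eqref{finite} and Lemma \ref{bead}(b). We will use two integers $m<m'$, which are fixed in \eqref{constants} below. The \textit{\textbf{profile}} $\Pi(Y)$ is the set of pairs of integers $(a,b)$ for which there is an open set $O\subset Y\setminus\{x\}$ with
\[
N_m\geq a\ \text{ at some point of }O,\qquad N_{m'}\leq b\ \text{ throughout }O.
\]
One may take $O$ to be the intersection of $Y$ with a rational ball, so $\{(a,b)\in\Pi(Y)\}$ is measurable. For a positive integer $D$, write $Y\preceq_DY'$ if
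\[
(a,b)\in\Pi(Y)\text{ and }a>D\quad\Longrightarrow\quad(a-D,\,b+D)\in\Pi(Y').
\]
Note that $Y\preceq_DY'\preceq_DY''$ implies $Y\preceq_{2D}Y''$.

\begin{lemma}\label{invariant}
If two paths in $\cG$ satisfy $(Y,x)\approx(Y',x')$, then $Y\preceq_DY'\preceq_DY$ for some $D$.
\end{lemma}
\begin{proof}
Let $\varphi$ be the local homeomorphism. Choose an open neighborhood $U$ of $x$ whose closure is in the domain of $\varphi$, and such that $U$ and $U'=\varphi(U)$ have their closures in $\{|y|>1\}$. Let $F\supset Y\setminus U$ and $F'\supset Y'\setminus U'$ be given by Lemma \ref{bead}(b). Choose an open neighborhood $V\subset U$ of $x$ such that $V$ misses $F$ and $V'=\varphi(V)$ misses $F'$.

The set $F$ joins $0$ to every point of $\partial U$. Therefore a set $W\subset V$ blocks a point $y\in U$ if and only if it meets every path in $\overline U$ from $\partial U$ to $y$. The same holds in $Y'$. It follows that $\varphi$ matches the bands in $V$ with the bands in $V'$, and preserves which points of $U$ they block.

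By \eqref{finite}, choose $D$ to bound the number of disjoint $m'$-bands not contained in $V$, and also the corresponding number for $V'$. On $U$, the map $\varphi$ changes $N_m$ and $N_{m'}$ by at most $D$. Outside $U$ we have $N_m\leq D$, since a band which blocks a point of $F$ meets $F$. So if $O$ witnesses $(a,b)\in\Pi(Y)$ with $a>D$, then $\varphi(O\cap U)$ witnesses $(a-D,b+D)\in\Pi(Y')$. The other direction is symmetric.
\end{proof}

\paragraph{Ladders.}
We now construct two modifications of the path which keep $x$ in place and have incompatible profiles.

Given a list $\Gamma$ of excursions, consider schedules whose intervals are interior to the lifetimes, are mapped into $A$, and contain all visits to the sphere $\Sigma$ in their interiors. Such schedules exist by compactness. Let $w(\Gamma)$ be the least possible number of intervals, and fix the first schedule of this size in some enumeration. With $j_0$ and $\varepsilon$ from Lemma \ref{good}, choose a positive integer $w$ such that
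\[
\nu^{\otimes j}[w(\Gamma)>w]\leq\varepsilon/2\qquad(1\leq j\leq j_0).
\]
We fix once and for all
\begin{equation}\label{constants}
m=2w+4,\qquad \ell=2m+1,\qquad m'=2\ell.
\end{equation}

Call a level $k$ cube $Q$ \textit{\textbf{clear}} for a path $B\in\cG$ if $x\in Q$, and the closed ball of radius $6r_k$ about $z_Q$ meets neither the closed unit ball nor $B[1,\infty)$. In that case $\Gamma(Q)=(e_1,\dots,e_j)$ consists of \emph{past} excursions $e_1,\dots,e_i$, which occur before $t$, and \emph{future} excursions, which occur during $(t,1)$. The pair $(\Gamma,i)$ is then \emph{admissible}, by which we mean that:
\begin{itemize}
\item $e_1$ starts outside $\Sigma$, and $e_i$ ends inside $\Sigma$;
\item each of $e_2,\dots,e_i$ starts on the side of $\Sigma$ on which its predecessor ends;
\item no past excursion meets a future excursion.
\end{itemize}

Fix such $B$ and $Q$, with $w(\Gamma)\leq w$. We identify $A$ and $\Sigma$ with their copies around $Q$. Let $I_1<\dots<I_q$ be the intervals of the fixed schedule which belong to past excursions. Let $c$ be the number of them whose two endpoints are mapped to opposite sides of $\Sigma$. Then $c$ is odd and $c\leq w$.

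Let $\alpha$ and $\beta$ be the first and last times in $[0,t]$ at which the path is in $B(I_1\cup\dots\cup I_q)$. Since this set lies in the open shell $A$, we may choose a short closed interval strictly before $\alpha$, and another strictly after $\beta$, within past excursions and with images $T_-,T_+\subset A$. The set $T_-$ is outside $\Sigma$, and $T_+$ is inside. All these choices can be made in terms of $(\Gamma,i)$.

For an even integer $n\geq2$, we use \emph{colors} $0,1,\dots,n+1$. The segments of $B|_{[0,t]}$ which remain when the interiors of $I_1,\dots,I_q$ are deleted avoid $\Sigma$. Give color $0$ to those outside $\Sigma$, and color $n+1$ to those inside.

A \textit{\textbf{ladder}} of length $n$ is a replacement of the path on $I_1,\dots,I_q$ which has the same endpoints, stays in $A$, and avoids the future excursions. It comes with a subdivision into finitely many nondegenerate closed colored segments, subject to the following conditions. Here $Y_v$ is the union of the images of all segments of color $v$, old and new.
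\begin{enumerate}
\item[(L1)] The color does not change at the endpoints of $I_1,\dots,I_q$. Within these intervals, consecutive colors differ by one.
\item[(L2)] $Y_v\cap Y_{v'}=\emptyset$ if $|v-v'|\geq2$. The set $S_v:=Y_v\cap Y_{v+1}$ consists exactly of the positions at which the color changes between $v$ and $v+1$.
\item[(L3)] Each of $Y_1,\dots,Y_n$ is path-connected. Every new segment of color $0$ hits $T_-$, and every new segment of color $n+1$ hits $T_+$.
\end{enumerate}
These conditions involve only $(\Gamma,i)$ and the new pieces. They imply that $Y_0\ni0$ and $Y_{n+1}\ni x$ are path-connected as well.

We only use two patterns of colors. In both, each interval passes monotonically from its initial color to its final color, except that $I_1$ first makes $(\ell-c)/2$ round trips starting from color $0$.
\begin{itemize}
\item In a \emph{wide} ladder, every round trip is $0,1,\dots,n+1,\dots,1,0$.
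\item In a \emph{narrow} ladder, the first round trip is of this form, and the others are $0,1,0$.
\end{itemize}
A \emph{strand} is a monotone passage through the colors $1,\dots,n$, in either direction, between $S_0$ and $S_n$. Strands occupy disjoint closed time intervals. A wide ladder has $\ell$ strands, and a narrow ladder has $c+2\geq3$. In both cases $|S_v|\leq\ell$ for all $v$. In the narrow case, $|S_v|\leq c+2\leq m/2$ for $v\geq1$.

\begin{lemma}\label{samepoint}
Inserting a wide or narrow ladder changes neither $t$ nor $x$.
\end{lemma}
\begin{proof}
The new pieces avoid $B[t,1]$, so $t$ is still a cut time. The first round trip hits $T_+$ and afterwards hits $T_-$. This gives chords $(u,v)$ and $(u',v')$ with
\[
u<\alpha\leq u'<v\leq\beta<v'.
\]
So the new path has no cut time in $[\alpha,\beta]$.

Now let $s<t$ lie outside $[\alpha,\beta]$, with $|B_s|\geq1$. The old path has a chord $a<s<b$, and $b\leq t$. If $a$ or $b$ were in $I_1\cup\dots\cup I_q$, then both would be in $[\alpha,\beta]$, and so would $s$. Hence this chord survives, and $s$ is not a cut time of the new path.
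\end{proof}

Put $L=Y_1\cup\dots\cup Y_n$ and $L^\circ=L\setminus(S_0\cup S_n)$. The \emph{complexity} of a narrow ladder is the largest number of pairwise disjoint continua in $L^\circ$ which meet every strand and have at most $m'$ boundary points in $L$. It is finite if the new pieces have no triple point. Indeed, three strands then have no common point, so the sets meeting all three have diameter bounded below, and Lemma \ref{count} applies.

\begin{lemma}\label{incompatible}
Let $n_0=2(D+2\ell+1)$. Suppose that two paths in $\cG$ are obtained from $B$ by inserting, respectively, a narrow ladder of length $n_0$ and complexity at most $\Lambda$, and a wide ladder of length $n_0+2\Lambda$. If they have the same $Y_0$ and $S_0$, then $Y^{\rm narrow}\preceq_DY^{\rm wide}$ fails.
\end{lemma}
\begin{proof}
In either space, a band which misses $S_0\cup S_n$ lies in one of the three disjoint open sets
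\[
Y_0\setminus S_0,\qquad L^\circ,\qquad Y_{n+1}\setminus S_n.
\]
At most $2\ell$ disjoint bands meet $S_0\cup S_n$. We make one observation about each of the three sets.

A continuum in $Y_0\setminus S_0$ blocks $x$ if and only if it meets every path in $Y_0$ from $0$ to $S_0$. It then blocks every point of $L\cup Y_{n+1}$. Thus the largest numbers $h$ and $h'$ of disjoint $m$-bands and $m'$-bands in $Y_0\setminus S_0$ are the same for both spaces. They are finite by \eqref{finite}.

A band in $L^\circ$ meets every strand, because $Y_0$ and $Y_{n+1}$ are path-connected.

A band in $Y_{n+1}\setminus S_n$ blocks no point of the path-connected set $Y_0\cup L$.

In the narrow space, take the nonempty open set $O=Y_{n_0}\setminus(S_{n_0-1}\cup S_{n_0})$. The sets $Y_2,Y_4,\dots,Y_{n_0}$ are disjoint $m$-bands which block each point of $O$. Therefore, on $O$,
\[
N_m\geq h+n_0/2,\qquad N_{m'}\leq h'+2\ell+\Lambda.
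\]
If $Y^{\rm narrow}\preceq_DY^{\rm wide}$, then the wide space contains a point $y$ with
\begin{equation}\label{witness}
N_m(y)\geq h+2\ell+1,\qquad N_{m'}(y)\leq h'+2\ell+\Lambda+D.
\end{equation}

In the wide space, a band in $L^\circ$ meets each of the $\ell$ strands and contains none of their endpoints. So each strand visits its boundary. As there are no triple points, the boundary has at least $\ell/2>m$ points. Hence $L^\circ$ contains no $m$-band. The first inequality in \eqref{witness} now shows that $y$ is blocked by a band in $Y_{n+1}\setminus S_n$, so $y\in Y_{n+1}$. But then the $m'$-bands $Y_2,Y_4,\dots,Y_n$ all block $y$, and
\[
N_{m'}(y)\geq h'+n_0/2+\Lambda=h'+2\ell+\Lambda+D+1.
\]
This contradicts the second inequality.
\end{proof}

Call a measurable set $E\subset\cG$ \emph{$D$-coherent} if $Y\preceq_DY'$ for every ordered pair of paths in $E$.

\begin{lemma}\label{escape}
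Fix $D$. There is a measurable function $p(\Gamma,i)$, strictly positive for $\nu^{\otimes j}$-almost every $\Gamma$ with $w(\Gamma)\leq w$ and every admissible $i$, with the following property. If $E$ is $D$-coherent, and $Q$ is clear for $B\in\cG$ with data $(\Gamma,i)$, then
\[
\Prob\big[\widetilde B^Q\notin E,\ x(\widetilde B^Q)=x(B)\ \big|\ B\big]\geq p(\Gamma,i).
\]
\end{lemma}
\begin{proof}
We may assume that $w(\Gamma)\leq w$, that the excursions satisfy (B2), and that their positions at distinct rational times are distinct; otherwise set $p=0$. The random schedule equals $\{I_1,\dots,I_q\}$ with some probability $\pi(\Gamma,i)>0$. Ladders stay in $A$, so conditioning the bridges to stay in $A^+$ only increases the probability of any set of ladders. We may therefore work with unconditioned bridges. We reveal them in two stages, using subintervals chosen by a fixed rule.

Each change of color is produced by a gate. We place it, by Lemma \ref{moves}(a), in a ball in $A$ which is disjoint from the excursions and from all pieces already revealed. Its halves receive the two required colors. Between gates, or next to an endpoint of one of the intervals, there remains a bridge which is to have a single color $v$. We ask it to stay in $A$, to avoid the future excursions and everything of another color, and to hit a target. For the two extreme colors, the targets are $T_-$ and $T_+$. For each other color, the target is one fixed short piece at the free end of a half-gate of that color. The set to be avoided is compact and $\cH^2$-null, and it misses both the target and the endpoints of the bridge. So each request has positive conditional probability by Lemma \ref{moves}(b). Together, the requests ensure (L1)--(L3).

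In the first stage, we reveal the $\ell$ gates between colors $0$ and $1$, and then the bridges of color $0$. This part of the pattern is common to wide and narrow ladders of all lengths. Let $H$ be the event that it succeeds. Then $H$ has positive probability, and on $H$ the sets $Y_0$ and $S_0$ are now fixed.

In the second stage, we reveal the rest. Given the first stage, let $p_{\rm n}(\Lambda)$ be the probability of completing it to a narrow ladder of length $n_0$ and complexity at most $\Lambda$. Let $p_{\rm w}(\Lambda)$ be the probability of completing it to a wide ladder of length $n_0+2\Lambda$. Placing the remaining gates and then the remaining bridges shows that, a.s.\ on $H$, we have $p_{\rm w}(\Lambda)>0$ for every $\Lambda$. In the same way $p_{\rm n}(\Lambda)>0$ for some $\Lambda$, since the complexity is a.s.\ finite by (B1). Hence
\[
p(\Gamma,i):=\pi(\Gamma,i)\,\sup_{\Lambda\in\mathbb N}\Ex\big[\mathbf 1_H\min\{p_{\rm n}(\Lambda),p_{\rm w}(\Lambda)\}\big]>0.
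\]
This quantity depends only on $(\Gamma,i)$ and $D$.

Fix $\Lambda$ and a successful first stage. By Lemma \ref{incompatible}, either none of these narrow completions is in $E$, or none of these wide completions is. By Lemma \ref{samepoint}, all of them preserve $x$. This proves the inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{diffuse}]
By Lemma \ref{invariant}, the event in question is contained in the union over $D$ of the sets $\cG\cap\{Y\preceq_DY^\circ\preceq_DY\}$. Each of these is $2D$-coherent. So it is enough to show, for every $D$, that a $D$-coherent set $E$ has probability zero.

Suppose not. Give path space a metric for locally uniform convergence which is bounded by the supremum distance. Choose a closed set $K\subset E$ with $\Prob[K]>0$, and write $K^\delta$ for its closed $\delta$-neighborhood.

By Lemma \ref{escape} and the choice of $w$, there is $p_0>0$ such that the sets
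\[
\cB_j=\{\Gamma:\ w(\Gamma)>w,\ \text{ or }\ p(\Gamma,i)<p_0\text{ for some admissible }i\}
\]
satisfy $\nu^{\otimes j}(\cB_j)\leq\varepsilon$ for $j\leq j_0$. Use these sets to define good cubes. Lemma \ref{good} holds for all points at once, so it applies to $x$. Moreover, a.s.\ on $\cG$ we have $x\notin B[1,\infty)$ by (B1), so $Q_k(x)$ is clear for all large $k$. By Fatou's lemma applied to averages over $k$, there are infinitely many $k$ with
\[
\Prob\big[B\in K,\ Q_k(x)\text{ is good and clear}\big]\geq\tfrac14\Prob[K].
\]
For such $k$, we sum over the cubes $Q$ of level $k$. Lemma \ref{escape} and \eqref{resample} give
\begin{align*}
\tfrac14\,p_0\,\Prob[K]
&\leq\sum_Q\Prob\big[\widetilde B^Q\in K^{12r_k}\setminus K,\ x(\widetilde B^Q)\in Q\big]\\
&=\sum_Q\Prob\big[B\in K^{12r_k}\setminus K,\ x(B)\in Q\big]
\ \leq\ \Prob\big[K^{12r_k}\setminus K\big].
\end{align*}
Since $K$ is closed, the right side tends to zero as $k\to\infty$. This is a contradiction.
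\end{proof}

We next pass from one fixed point to all the points of a fixed space.

\begin{lemma}\label{allpoints}
For every separable metric space $Z$,
\[
\Prob\big[\cG,\ (X,x)\approx(Z,z)\text{ for some }z\in Z\big]=0.
\]
\end{lemma}
\begin{proof}
Let $Z^*$ be the set of $z$ such that $(Z,z)\approx(X,x)$ for some path in $\cG$. Each point of $Z^*$ has a neighborhood homeomorphic to an open subset of a locally connected continuum. By Lemma \ref{bead}(c) and (T2), this neighborhood contains only countably many points of $Z^*$. Countably many such neighborhoods cover $Z^*$, so $Z^*$ is countable. It therefore suffices to fix a path in $\cG$, with pair $(X^\circ,x^\circ)$, and show that $\Prob[\cG,\,(X,x)\approx(X^\circ,x^\circ)]=0$.

The fixed path visits $x^\circ$ at most twice. Hence $x^\circ$ has arbitrarily small punctured neighborhoods which are unions of at most four connected \emph{arms}, the images of short open intervals just before and after the visits. Now $Y\setminus\{x\}$ is open and closed in $X\setminus\{x\}$. So a local homeomorphism carries $Y$, near $x$, onto a set which agrees near $x^\circ$ with the union of $x^\circ$ and some of the arms. This leaves at most $16$ possibilities for $(Y,x)$ up to $\approx$. Each is either realized by no path in $\cG$, or has probability zero by Proposition \ref{diffuse}.
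\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For a closed interval $J\subset(0,1)$ with rational endpoints, let $\cG_J$ be the event that the rescaled increments of $B$ on $J$ satisfy the conditions defining $\cG$. On this event, let $x_J\in B(J)$ be the corresponding point. It differs from both endpoints of the piece. The increments of $B$ after $J$, and the reversed increments before $J$, are Brownian motions independent of those on $J$. By (B1), a.s.\ $x_J$ is not visited outside $J$, and so
\[
(X,x_J)\approx(B(J),x_J).
\]
Events $\cG_J$ for disjoint intervals are independent, and they have the same positive probability by Lemma \ref{positive}. So a.s.\ every open interval in $(0,1)$ contains some $J$ for which $\cG_J$ occurs. In particular, the points $x_J$ are dense in $X$.

(i) Any nonempty open subset of $X$ contains some $x_J$. Apply Lemma \ref{allpoints} to each of the countably many $J$. For an independent copy of $X$, condition on that copy.

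(ii) For $I=[a,b]\subset(0,1)$ with rational endpoints, let $Z_I=B([0,1]\setminus(a,b))$. If $J\subset(a,b)$, then the conditional law of the increments on $J$, given the path outside $(a,b)$, is absolutely continuous with respect to Wiener measure. By Lemma \ref{allpoints}, a.s.\ there are no such $I$ and $J$, with $\cG_J$ occurring, for which $(X,x_J)\approx(Z_I,z)$ for some $z\in Z_I$.

Suppose that a homeomorphism $\varphi$ between open subsets of $X$ moves a point. Then there is a nonempty open set $U$ with $\varphi(U)\cap U=\emptyset$. Choose $I$ with $B(I)\subset U$, and $J$ interior to $I$ such that $\cG_J$ occurs. The point $z=\varphi(x_J)$ is not in the compact set $B(I)$. Hence $(X,x_J)\approx(X,z)\approx(Z_I,z)$, which we have just excluded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use a theorem of Eda \cite{Eda}: if two one-dimensional locally connected continua are not semi-locally simply connected at any point, then every isomorphism between their fundamental groups is induced by a homeomorphism, up to a change of base point.

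The trace is a locally connected continuum, and it is one-dimensional by (B2) and (T1). On $\cG$, the set $Y$ contains a simple closed curve. Otherwise it would contain a unique arc from $0$ to $x$, and each point of that arc would block $x$, contrary to Lemma \ref{bead}(a). Using the events $\cG_J$, we see that every nonempty open subset of $X$ contains a simple closed curve. Such a curve is a retract of the one-dimensional space $X$ \cite[Chapter VI]{HW}, so it is not contractible in $X$.

Thus Eda's theorem applies. The first claim follows from Theorem \ref{thm1}(i). By Theorem \ref{thm1}(ii), an automorphism is just a change of base point along a loop, so it is inner.
\end{proof}

\section{Proof of Theorem 2}

Here the path returns infinitely often to each of its own pieces, and the intersection relation records these returns. We use the frequency of journeys between two pieces to recover the Green function.

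Let $G$ be the symmetric Green function of $M$ with mean zero, so that $-\Delta G(\cdot,y)=\delta_y-1/\Vol(M)$. It is continuous off the diagonal, and
\begin{equation}\label{green}
4\pi\,d(y,z)\,G(y,z)\to1\qquad\text{as }d(y,z)\to0.
\end{equation}
For disjoint compact sets $F_1,F_2\subset M$, let $\Capa(F_1,F_2)$ be the infimum of $\int|\nabla f|^2$ over Lipschitz functions $f:M\to[0,1]$ which equal $0$ near $F_1$ and $1$ near $F_2$. When both sets are nonpolar, the classical duality between potentials and charges gives
\begin{equation}\label{duality}
R(F_1,F_2):=\frac1{\Capa(F_1,F_2)}=\inf_{\mu_1,\mu_2}\iint G\,d(\mu_1-\mu_2)\,d(\mu_1-\mu_2)\in(0,\infty),
\end{equation}
where $\mu_i$ ranges over probability measures of finite energy on $F_i$.

For a path $\gamma$, let $n_T(F_1,F_2)$ be the largest $k$ for which there are times $s_1<t_1<\dots<s_k<t_k$ in $[0,T]$ with $\gamma(s_i)\in F_1$ and $\gamma(t_i)\in F_2$. The next lemma is a continuous form of the commute time identity \cite{CRRST}.

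\begin{lemma}\label{rate}
Let $\gamma$ be Brownian motion on $M$, with generator $\frac12\Delta$. A.s., for all nondegenerate compact intervals $I,J$ with $\gamma(I)\cap\gamma(J)=\emptyset$,
\[
\lim_{T\to\infty}\frac{n_T(\gamma(I),\gamma(J))}{T}=\frac{\Capa(\gamma(I),\gamma(J))}{2\Vol(M)}.
\]
\end{lemma}
\begin{proof}
We first prove the formula for fixed disjoint compact sets $F_1,F_2$. The limit is unaffected by a time shift, and the heat kernel has a density, so we may start from normalized volume.

Suppose first that both sets are closures of smooth open sets. Let $f$ be $0$ on $F_1$, $1$ on $F_2$, and harmonic elsewhere. Then $\Delta f$ is the difference of two positive measures, carried by $\partial F_1$ and $\partial F_2$, each of mass $\Capa(F_1,F_2)$. The It\^o--Tanaka formula gives
\[
df(\gamma)=d\mathcal M+dL^1-dL^2.
\]
Here $\mathcal M$ is a martingale whose quadratic variation grows at a bounded rate, and $L^i$ increases only on $F_i$. By the ergodic theorem, $L^1_T/T\to\Capa(F_1,F_2)/(2\Vol(M))$. Integrate the displayed identity over the successive intervals which run from a visit to $F_1$ until the next visit to $F_2$. Up to time $T$, the left side gives $n_T+O(1)$, and the right side gives $L^1_T+o(T)$. This proves the formula for smooth sets.

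For general compact sets, the count is additive over adjacent time intervals up to an error of at most one. By the subadditive ergodic theorem, $n_T/T$ has a deterministic limit, which is within $1/T$ of $\Ex[n_T]/T$ for every $T$. Take smooth closed neighborhoods decreasing to $F_1$ and $F_2$. For fixed $T$, their counts decrease to $n_T(F_1,F_2)$ by compactness. So their expectations converge, and hence so do their limiting rates. Their capacities converge to $\Capa(F_1,F_2)$ by its definition. This proves the formula for fixed compact sets.

The Markov property now gives the lemma for intervals with rational endpoints. Adding to either set a ball of radius $\eta$ centered on it increases $\Capa^{1/2}$ by $O(\eta^{1/2})$: multiply $f$ or $1-f$ by a cutoff function of energy $O(\eta)$. So $\Capa(\gamma(I),\gamma(J))$ is continuous in the endpoints of $I$ and $J$. Since $n_T$ is monotone in both sets, approximation by rational intervals from inside and outside gives the general case.
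\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\Omega_M$ be the set of paths which have dense range, map every nondegenerate compact interval to a nonpolar set, and satisfy the conclusion of Lemma \ref{rate}. It has full measure. Density follows from ergodicity. Nonpolarity holds because the occupation measure of a bounded interval has finite expected energy, by \eqref{green} and the bound $\Ex[d(\gamma(s),\gamma(t))^{-1}]=O(1+|t-s|^{-1/2})$.

Let $\gamma,\gamma',\theta$ be as in the theorem. We mark objects on $M'$ with a prime. The formula $\Phi(\gamma(s))=\gamma'(\theta(s))$ defines a bijection between the two ranges. For intervals $I,J$ with disjoint images,
\[
n_T(\gamma(I),\gamma(J))=n'_{\theta(T)}(\gamma'(\theta I),\gamma'(\theta J)).
\]
By Lemma \ref{rate}, the ratio $\theta(T)/T$ has a finite positive limit. Hence there is $\lambda\in(0,\infty)$, independent of $I$ and $J$, such that
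\begin{equation}\label{resist}
R(\gamma(I),\gamma(J))=\lambda\,R'(\gamma'(\theta I),\gamma'(\theta J)).
\end{equation}

Take four distinct points $y_i=\gamma(s_i)$, and let $F_i$ be the image of an interval shrinking to $s_i$. Write $e(F_i)$ for the infimum of $\iint G\,d\mu\,d\mu$ over probability measures on $F_i$. By \eqref{duality} and the continuity of $G$,
\[
R(F_i,F_j)=e(F_i)+e(F_j)-2G(y_i,y_j)+o(1)\qquad(i\neq j).
\]
The terms $e(F_i)$ cancel in $R(F_1,F_3)+R(F_2,F_4)-R(F_1,F_4)-R(F_2,F_3)$. The same holds on $M'$. So \eqref{resist} shows that the function $g(y,z)=G(y,z)-\lambda G'(\Phi y,\Phi z)$ satisfies
\begin{equation}\label{cross}
g(y_1,y_3)=g(y_1,y_4)+g(y_2,y_3)-g(y_2,y_4).
\end{equation}

We claim that $\Phi$ extends to a homeomorphism. The closure of its graph is compact, and projects onto both $M$ and $M'$. Let $(y,y')$ and $(z,z')$ be distinct points of this closure, approximated by $(u_k,\Phi u_k)$ and $(v_k,\Phi v_k)$. Then $u_k\neq v_k$ for large $k$. Fix distinct points $y_2,y_4$ in the range of $\gamma$, other than $y,z$, whose images are other than $y',z'$. By \eqref{cross}, the sequence $g(u_k,v_k)$ is bounded. By \eqref{green}, this means that $y=z$ if and only if $y'=z'$. So the closure is the graph of a bijection $M\to M'$, which is a homeomorphism by compactness. We still call it $\Phi$.

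By continuity, \eqref{cross} holds for any four distinct points of $M$. Hence, for each $y$, the function $g(y,z)$ stays bounded as $z\to y$. Using \eqref{green} again, we get
\[
\lim_{z\to y}\frac{d'(\Phi y,\Phi z)}{d(y,z)}=\lambda\qquad\text{for every }y\in M.
\]
Applied along minimizing geodesics, this shows that $\Phi$ is $\lambda$-Lipschitz and that $\Phi^{-1}$ is $\lambda^{-1}$-Lipschitz. Therefore $\Phi$ multiplies all distances by $\lambda$.
\end{proof}

\end{document}
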